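\documentclass[11pt,a4paper]{article}
\usepackage[text={16.5cm,23.0cm},centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\GH}{\mathcal{GH}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{Convex cores of anti-de Sitter spacetimes with particles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
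We study convex globally hyperbolic maximal anti-de Sitter 3-manifolds with particles of cone angles less than $\pi$. We prove that every pair of hyperbolic cone metrics with these angles is induced on the boundary of the convex core of exactly one such spacetime, and that a non-Fuchsian spacetime is determined by its two bending laminations. This settles both of Mess's questions in the presence of particles. In particular, the composition of two left earthquakes along filling laminations of a cone surface has a unique fixed point, and we show that this fixed point is non-degenerate. The proof rests on an integral formula, obtained by combining projective duality with the generalized complex structure of the isometry group.
\end{abstract}

\setlength{\parindent}{0pt}
\setlength{\parskip}{7pt plus 2pt minus 1pt}

\section{Introduction}

\paragraph{\bf Convex cores} A globally hyperbolic maximal anti-de Sitter 3-manifold with a closed Cauchy surface $S$ of genus at least two contains a smallest non-empty convex subset, its convex core. Mess \cite{Mess} showed that this core is bounded by two pleated surfaces, with hyperbolic metrics $m_\pm$ and measured bending laminations $\lambda_\pm$. In analogy with Thurston's conjectures on quasi-Fuchsian manifolds, he asked whether either pair determines the spacetime.

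Bonsante and Schlenker \cite{BS2} realized all filling pairs of laminations and proved uniqueness for small ones. Diallo \cite{Di} realized all pairs of metrics. Uniqueness for arbitrary bending laminations was proved recently by Prosanov, Schlenker and Smith \cite[Theorem 1.1.7]{PSS}. Both of Thurston's conjectures are theorems of Dular and Schlenker \cite{DS1,DS2}.

\paragraph{\bf Particles} In 3d gravity, a massive point particle is a cone singularity along a timelike line. Bonsante and Schlenker \cite{BS1} extended Mess's description to convex spacetimes with particles of angles less than $\pi$. The metrics $m_\pm$ are then hyperbolic cone metrics, and the laminations $\lambda_\pm$ avoid the cone points. The problem list of Barbot et al.~\cite[Section 3.3]{Open} raises both of Mess's questions in this setting.

{\bf Question 1:} Is a non-Fuchsian spacetime with particles determined by $(\lambda_+,\lambda_-)$?

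{\bf Question 2:} Is every pair of cone metrics equal to $(m_+,m_-)$ for a unique spacetime with particles?

All filling pairs of laminations are realized by \cite[Theorem 1.11]{BS2}. When the angles are of the form $2\pi/k$, one can pass to a non-singular branched cover. For general angles, however, the holonomy is not discrete, and the convex core is not the quotient of the convex hull of a limit curve. To our knowledge, uniqueness in both questions and existence in the second have remained open.

\paragraph{\bf Earthquakes} By \cite{BS2}, the spacetimes with prescribed bending laminations correspond to the fixed points of a composition of two left earthquakes. The infinitesimal form of Question 1 therefore reads as follows.

{\bf Question 3:} Are the fixed points of a composition of two left earthquakes along filling laminations of a cone surface non-degenerate?

We answer all three questions affirmatively, for all cone angles in $(0,\pi)$ and without restrictions on the laminations or metrics (Theorems \ref{thm:bending}, \ref{thm:metric} and Corollary \ref{cor:fixed}).

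\paragraph{\bf Duality and generalized complex numbers} Our method has a parallel in the work of Meusburger and Scarinci \cite{MS} on the duals of Danciger's ideal tetrahedra \cite{Da}. Projective duality turns the dihedral angles of an ideal tetrahedron into the edge lengths of a lightlike one. Both are governed by one parameter in the algebra $\R[\ell]/(\ell^2-1)$, whose argument records the bending and whose modulus records the shearing.

We apply duality and multiplication by $\ell$ to the whole boundary of a convex core. By duality, a deformation that preserves the bending measure becomes a length preserving deformation of the set of support planes. Multiplication by $\ell$ converts it into an infinitesimal isometric deformation of the pleated surface. We pair the two deformations of the future boundary with those of the past boundary along the normal geodesics of the former. This produces an exact 2-form that is a sum of four non-negative terms (Proposition \ref{prop:w}). The computation is local and uses no boundary at infinity, which is why it tolerates particles.

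Integral formulas of this kind go back to Blaschke's proof of the infinitesimal rigidity of ovaloids, see \cite{Sp}. The equivalence of rigidity for bending laminations and for induced metrics is due to Bonahon \cite{Bo} in hyperbolic geometry. Danciger, Maloni and Schlenker \cite{DMS} used multiplication by $\ell$ to the same effect for ideal anti-de Sitter polyhedra.

\paragraph{\bf Lengths of bending laminations} A second integral formula gives the compactness needed for the global statements. We show in Proposition \ref{prop:length} that the length of each bending lamination on the \emph{opposite} boundary satisfies
\[
L_{m_\mp}(\lambda_\pm)\leq 2A,
\]
where $A$ is the area of a hyperbolic metric on $S$ with the given cone angles.

{\setlength{\parskip}{0pt}\tableofcontents}

\section{Spacetimes with particles and their duals}

\subsection{Anti-de Sitter space and generalized complex numbers}

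We model anti-de Sitter space on the quadric $\la x,x\ra=-1$ in $\R^{2,2}$. A point $p$ of the quadric is dual to the spacelike plane $p^\perp$. An infinitesimal isometry is a skew endomorphism $\kappa$ of $\R^{2,2}$, which we identify with the 2-form $\kappa(x,y)=\la\kappa x,y\ra$.

The infinitesimal isometries form the Lie algebra $\mathfrak{sl}_2$ over $\R[\ell]/(\ell^2-1)$, see \cite{Da,MS}. Multiplication by $\ell$ acts as $+1$ and $-1$ on its two simple ideals, and so agrees up to sign with the Hodge operator. We fix the sign by
\begin{equation}\label{eq:hodge}
(\ell\kappa)(x,y)\,\vol=\kappa\wedge x^\flat\wedge y^\flat,\qquad\qquad x^\flat=\la x,\cdot\,\ra,
\end{equation}
where $\vol$ is a unit volume form on $\R^{2,2}$. This operation commutes with $\mathrm{SO}_0(2,2)$.

\subsection{Cone surfaces and earthquakes}

Let $S$ be a closed oriented surface of genus $g$ with $N\geq1$ marked points, and let $S^\circ$ be their complement. We assume $3g-3+N>0$, since otherwise there is nothing to deform, and we fix angles $\Theta_1,\dots,\Theta_N\in(0,\pi)$. Let $\cT$ be the Teichm\"uller space of hyperbolic metrics with these cone angles. All of them have area $A=-2\pi\chi(S)+\sum_i(2\pi-\Theta_i)$.

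Let $\ML$ be the space of measured laminations on $S^\circ$. We write $L_m(\lambda)$ for the length, $i(\lambda,\mu)$ for the intersection number and $E^t_\lambda$ for the left earthquake flow, with generating vector field $e_\lambda$. A pair $(\lambda,\mu)$ \emph{fills} if $i(\lambda,\nu)+i(\mu,\nu)>0$ for all $\nu\in\ML\setminus\{0\}$. We use the following standard facts.

\begin{enumerate}
\item[(F1)] There is a homeomorphism $\ML\cong\R^{6g-6+2N}$ compatible with scaling. Geodesic laminations stay at a definite distance from the cone points and minimize length in their isotopy class on $S^\circ$ \cite{DP,BS1}.
\item[(F2)] For each $m\in\cT$, the map $\lambda\mapsto E^1_\lambda m$ is a homeomorphism $\ML\to\cT$. For $h=E^{\pm1}_\lambda m$ one has $|L_h(\mu)-i(\lambda,\mu)|\leq L_m(\mu)$ \cite{BS1}.
\item[(F3)] Holonomy identifies $\cT$ locally with the character variety of $\pi_1S^\circ$ with fixed peripheral conjugacy classes. For Goldman's symplectic form, suitably normalized, $e_\lambda$ is the Hamiltonian vector field of $L(\lambda)$. The derivative of $L(\mu)$ along $e_\lambda$ is $\iint\cos\varphi\,d\lambda\,d\mu$, where $\varphi$ is the angle at a crossing of leaves \cite{Go,Ke1,Mo}.
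\end{enumerate}

We also need the version for cone surfaces of Kerckhoff's analyticity theorem \cite{Ke2}.

\begin{lemma}\label{lem:analytic}
The developed leaves of laminations, and the earthquake and bending cocycles along them, depend analytically on $m\in\cT$. Their derivatives in $m$ are continuous in the leaf and in the lamination, respectively. In particular, $E^t_\lambda$ and $e_\lambda$ depend continuously on $\lambda$ in the $C^\infty$ topology.
\end{lemma}

\begin{proof}
By (F1), the unit tangent vectors of all leaves for a metric $m$ lie in a compact set $\Omega$ that is invariant under the geodesic flow of $S^\circ$. Consider the flat $\C\mathrm P^1$-bundle over $\Omega$ defined by the holonomy. The forward and backward endpoints of the leaves are invariant sections, and each is uniformly attracting for one direction of the flow. By the contraction principle, these sections persist for all holonomies $\rho$ in a complex neighbourhood, continuously on $\Omega$ and holomorphically in $\rho$. For holonomies of nearby cone metrics they are the endpoints of the corresponding leaves.

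Hence the generator $X_l(\rho)$ of translations along a leaf $l$ is continuous in $l$ and holomorphic in $\rho$. The earthquake and bending cocycles are the ordered exponentials of $tX_l\,d\lambda$ and $\ell X_l\,d\lambda$ along transverse arcs \cite{EM,BB}. They are therefore holomorphic in $\rho$ and continuous in $\lambda$, locally uniformly. Cauchy's estimates give the statements about derivatives.
\end{proof}

\subsection{Convex cores and their support planes}

Let $\GH$ be the space of marked convex globally hyperbolic maximal anti-de Sitter structures on $S\times\R$ with particles of angles $\Theta_i$, as defined in \cite{BS1}. The holonomy of $M\in\GH$ is given by a pair $(h_l,h_r)\in\cT\times\cT$. We call $M$ \emph{Fuchsian} if $h_l=h_r$.

\begin{theorem}[Bonsante, Schlenker \cite{BS1}]\label{thm:BS}
The map $M\mapsto(h_l,h_r)$ identifies $\GH$ with $\cT\times\cT$. Each $M$ has a compact convex core $C$, which is a totally geodesic surface if $M$ is Fuchsian. Otherwise, $C$ is bounded by two disjoint locally convex spacelike Cauchy surfaces $\partial_\pm C$, with $\partial_+C$ in the future. They are orthogonal to the particles, carry metrics $m_\pm\in\cT$ and are pleated along $\lambda_\pm\in\ML\setminus\{0\}$. One has
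\begin{equation}\label{eq:mess}
h_l=E^{1}_{\lambda_+}m_+=E^{-1}_{\lambda_-}m_-,\qquad\qquad h_r=E^{-1}_{\lambda_+}m_+=E^{1}_{\lambda_-}m_-.
\end{equation}
\end{theorem}

For Fuchsian $M$ we set $\lambda_\pm=0$ and $m_\pm=h_l$. By (F2), Lemma \ref{lem:analytic} and invariance of domain, each of the pairs $(m_+,\lambda_+)$ and $(m_-,\lambda_-)$ gives a homeomorphism $\GH\to\cT\times\ML$.

Until the end of Section \ref{sec:rigid} we fix a non-Fuchsian $M$. Let $G_\pm$ be the set of pairs $(z,p)$, where $z\in\partial_\pm C$ and $p$ is the unit normal of a support plane at $z$ that points into $C$. We regard $z$ and $p$ as vectors in $\R^{2,2}$ by developing the universal cover of the complement of the particles. Then $p$ is the point dual to the support plane. The plane $T=\{z,p\}^\perp$ is Euclidean and is oriented by $S$.

With the metric $|dz|^2+|dp|^2$, the set $G_\pm$ is the surface obtained by grafting $m_\pm$ along $\lambda_\pm$, see \cite{BB}. It is bi-Lipschitz to $S$. Convexity gives
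\begin{equation}\label{eq:legendre}
\la dz,p\ra=\la z,dp\ra=0,\qquad\qquad \la dz(v),dp(v)\ra\geq0 .
\end{equation}
A \emph{plaque} is a component of the complement of the bending lamination. Over the plaques, $p$ is locally constant. The rest of $G_\pm$ is a union of \emph{lines}, along which $z$ runs through a leaf and $p$ is constant. Over a closed leaf the lines form an annulus.

On a line, let $(l,n)$ be a positive orthonormal basis of $T$ with $l$ tangent to the leaf. Then $n$ is constant along the line, and $P=\mathrm{Span}(p,n)$ represents the geodesic dual to the leaf. The bending measure defines a local Lipschitz function $\sigma$, constant on lines and plaques, with
\begin{equation}\label{eq:dp}
dp=n\,d\sigma .
\end{equation}
Thus the bending measure is arc length on the dual side. As laminations have zero area, $dz$ is parallel to $l$ at almost every point of the union of lines. We write $dz=l\,dt$ there.

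\section{The normal projection}

\subsection{Matching the two boundary components}

Without particles, the normals of $\partial_+C$ are the gradient lines of the cosmological time studied in \cite{BB}. We use them to compare the two sides of $C$.

\begin{proposition}\label{prop:normal}
There is a Lipschitz function $\tau:G_+\to(0,\tfrac\pi2)$ such that $(z,p)\mapsto\cos\tau\,z+\sin\tau\,p$ is a bi-Lipschitz homeomorphism $G_+\to\partial_-C$. It respects orientations, markings and cone points.
\end{proposition}

\begin{proof}
By convexity, the map $(z,p,s)\mapsto\cos s\,z+\sin s\,p$ is locally bi-Lipschitz for $0<s<\frac\pi2$. It makes $G_+\times(0,\frac\pi2)$ an anti-de Sitter spacetime with particles, in which the levels of $s$ are Cauchy surfaces. For small $s$ this spacetime is a collar of $\partial_+C$ in $C$, and so it embeds in $M$ by maximality. Denote by $\gamma_\zeta(s)$ the normal geodesic starting at $\zeta\in G_+$.

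Let $B$ be the compact set of all $\zeta$ for which $\gamma_\zeta$ stays in $C$ for $s<\frac\pi2$. For $\zeta\in B$, the geodesic has an endpoint in $C$ at $s=\frac\pi2$. By compactness, the final velocities of these geodesics are bounded.

Suppose that $\zeta\in B$, with endpoint $x$. Since $\lambda_+\neq0$, we can join $\zeta$ to a complete line by a path on which $p$ is constant. Along this path and this line, the developed normals all focus at $p$. In the local model around $x$, which may lie on a particle, they therefore all end at $x$, and so they belong to $B$. Along the line, their final velocities $-z$ trace a complete geodesic in the hyperbolic plane or cone of unit timelike vectors at $x$. Such a geodesic is unbounded, a contradiction.

Hence every $\gamma_\zeta$ meets the Cauchy surface $\partial_-C$, exactly once, at a time $\tau(\zeta)\in(0,\frac\pi2)$. As $\partial_-C$ is compact, connected and spacelike, it is the graph of $\tau$, the function $\tau$ is Lipschitz, and the parametrization is bi-Lipschitz.
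\end{proof}

From now on we work on the surface $\Sigma=G_-$. It carries the maps $z_-,p_-$ and, through $\Sigma\to\partial_-C\to G_+$, the maps $z_+,p_+$. All four are Lipschitz and equivariant, and
\begin{equation}\label{eq:corr}
z_-=\cos\tau\,z_++\sin\tau\,p_+,\qquad \la z_-,p_+\ra=-\sin\tau<0,\qquad \la z_+,p_-\ra<0 .
\end{equation}
Let $Z_\pm\subset\Sigma$ be the closed set where $z_\pm$ lies on a leaf. The \emph{lines of} $Z_\pm$ are the preimages of the lines of $G_\pm$.

The plane $F=\{z_+,z_-\}^\perp$ equals $T_+$, and $z_\pm^\perp=F\oplus\R p_\pm$. We choose the sign of $\vol$ such that $(z_-,p_-)$ followed by a positive basis of $T_-$ is positive. Then
\[
\Delta=\vol(p_+,p_-,e_1,e_2)>0
\]
for a positive orthonormal basis $e_1,e_2$ of $F$.

Let $a_\pm$ be the projection of $dp_\pm$ to $F$ along $p_\pm$, and let $b_\pm$ be the orthogonal projection of $dz_\pm$ to $F$. These $F$-valued 1-forms satisfy
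\begin{equation}\label{eq:ab}
b_-=\cos\tau\,b_++\sin\tau\,a_+ .
\end{equation}
We write $x\times y=x_1y_2-x_2y_1$ on $F$, with the wedge product understood for forms.

\begin{lemma}\label{lem:positive}
At almost every point of $\Sigma$ and for all $\alpha\in F$, the 2-forms
\[
\la\alpha,a_\pm\ra\wedge(\alpha\times b_\pm),\qquad a_+\times a_-,\qquad b_+\times b_-
\]
are non-negative. The last one is positive almost everywhere outside $Z_-$.
\end{lemma}

\begin{proof}
Outside $Z_-$ we have $a_-=0$, and $b_-$ is an orientation preserving isomorphism. If the point is also outside $Z_+$, then $a_+=0$ and $b_-=\cos\tau\,b_+$, which gives the claim. At almost every point of $Z_+\setminus Z_-$ we have $b_+=l\,dt$ and $a_+=n\,d\sigma$, with $dt\wedge d\sigma>0$ by \eqref{eq:ab}. Then
\[
\la\alpha,a_+\ra\wedge(\alpha\times b_+)=\la\alpha,n\ra^2\,dt\wedge d\sigma,\qquad\qquad b_+\times b_-=\sin\tau\,dt\wedge d\sigma .
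\]

On $Z_-$ we use the forms $dt,d\sigma$ of $G_-$. The two projections $T_-\to F$ used above preserve orientation, and each is the inverse adjoint of the other. Hence $b_-=y\,dt$ and $a_-=c\,Jy\,d\sigma$, where $y\neq0$, $c>0$ and $J$ is the rotation by $\frac\pi2$. This gives
\[
\la\alpha,a_-\ra\wedge(\alpha\times b_-)=c\,\la\alpha,Jy\ra^2\,dt\wedge d\sigma .
\]
Since $z_+$ and $p_+$ are Lipschitz functions of $z_-$, we have $a_+=x\,dt$ and $b_+=x'\,dt$ for some $x,x'\in F$. The forms $\la\alpha,a_+\ra\wedge(\alpha\times b_+)$ and $b_+\times b_-$ therefore vanish. Finally, by \eqref{eq:legendre} and \eqref{eq:ab},
\[
a_+\times a_-=c\,\la x,y\ra\,dt\wedge d\sigma=c\,\big(\cos\tau\,\la x,x'\ra+\sin\tau\,|x|^2\big)\,dt\wedge d\sigma\geq0 .\qedhere
\]
\end{proof}

The projection also puts the two laminations in transverse position.

\begin{lemma}\label{lem:cross}
Every line of $Z_\pm$ meets $Z_\mp$. At a point of $Z_+\cap Z_-$ one has $P_+\oplus P_-=\R^{2,2}$, and all lines of $Z_+$ close to this point meet all lines of $Z_-$ close to it.
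\end{lemma}

\begin{proof}
The functions $-\la z_\pm,p_\mp\ra$ are positive and bounded on $\Sigma$. If $p_\mp$ were constant along a line of $Z_\pm$, the corresponding function would solve $y''=y$ on $\R$. This is impossible, which proves the first claim.

At a point of $Z_+\cap Z_-$ we have $\la n_+,z_-\ra=0$. Near this point, the equation $\la n_+,\cdot\,\ra=0$ describes the timelike plane swept out by the normals along the given line of $G_+$. If $\la n_+,l_-\ra=0$, the entire leaf of $\lambda_-$ stays in this plane. Then $p_+$ is constant along it, which we have just excluded. Hence $\la n_+,l_-\ra\neq0$. The leaf thus crosses the plane transversally, and this persists for nearby lines.

A vector in $P_+\cap P_-$ is orthogonal to $z_+,z_-,l_+$ and so is a multiple of $n_+$. It is also orthogonal to $l_-$, and therefore vanishes.
\end{proof}

\subsection{Lengths of bending laminations}

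We apply Stokes' theorem on $\Sigma$ to 1-forms that are locally finite sums $\sum f_i\,dg_i$ with Lipschitz functions $f_i,g_i$. Their differentials are the bounded forms $\sum df_i\wedge dg_i$. All our 1-forms are bounded near the cone points, which therefore contribute no boundary terms.

\begin{proposition}\label{prop:length}
One has $L_{m_\mp}(\lambda_\pm)\leq2A$. Moreover, $L_{m_\mp}(\nu)<L_{m_\pm}(\nu)$ for every $\nu\neq0$ with $i(\nu,\lambda_\pm)=0$. In particular, the pair $(\lambda_+,\lambda_-)$ fills.
\end{proposition}

\begin{proof}
By time reversal it suffices to treat the upper signs. If $i(\nu,\lambda_+)=0$, the leaves of $\nu$ lift to curves in $G_+$ with constant $p_+$. Along them $|dz_-|^2=\cos^2\tau\,|dz_+|^2-d\tau^2$. As $\min\tau>0$, the strict inequality follows from (F1). A lamination $\nu\neq0$ with $i(\nu,\lambda_+)=i(\nu,\lambda_-)=0$ would satisfy two opposite strict inequalities, so the pair fills.

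For the first claim, we integrate the differential of the 1-form $\vol(z_-,p_-,p_+,dz_-)$. We have $p_+\equiv\sin\tau\,z_--c\,p_-$ modulo $T_-$. Here $c=\la p_+,p_-\ra\geq\cos\tau>0$, since $c/\cos\tau$ is the hyperbolic cosine of the angle between $p_-$ and the geodesic from $z_-$ to $z_+$. The differential is therefore
\[
-2\sin\tau\,dA_-+c\,\vol(z_-,p_-,dp_-,dz_-)+\vol(z_-,p_-,dp_+,dz_-),
\]
where $dA_-$ is the area form of $\partial_-C$. The second term is $c\,dt\wedge d\sigma\geq0$ on $Z_-$ and zero elsewhere.

The third term vanishes almost everywhere outside $Z_+\setminus Z_-$. On this set we use the forms $dt,d\sigma$ of $G_+$. Let $n'$ be the orthogonal projection of $n_+$ to $T_-$. Since $n_+\perp z_-$ and $p_-$ is timelike, $|n'|\geq1$. Equation \eqref{eq:corr} gives $\la n',\partial_tz_-\ra=0$ and $\la n',\partial_\sigma z_-\ra=\sin\tau>0$. The third term thus equals $|n'|\,|\partial_tz_-|\,dt\wedge d\sigma$, and
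\[
\int_{Z_+\setminus Z_-}|\partial_tz_-|\,dt\wedge d\sigma\leq2\int\sin\tau\,dA_-\leq2A .
\]
As $\lambda_-$ has zero area, the left hand side is the length of the image of $\lambda_+$ in $\partial_-C$. By (F1) it is at least $L_{m_-}(\lambda_+)$.
\end{proof}

\section{Infinitesimal rigidity}\label{sec:rigid}

In this section we show that $M$ has no infinitesimal deformation that preserves both bending laminations. By \eqref{eq:mess}, such deformations take the following form.

\begin{definition}\label{def:flex}
A flex of $M$ is a pair of vectors $\dot m_\pm\in T_{m_\pm}\cT$ with
\[
dE^{1}_{\lambda_+}\dot m_+=dE^{-1}_{\lambda_-}\dot m_-,\qquad\qquad dE^{-1}_{\lambda_+}\dot m_+=dE^{1}_{\lambda_-}\dot m_- .
\]
\end{definition}

\subsection{Flexes and their duals}

Given a flex, choose paths of metrics tangent to $\dot m_\pm$ and bend them along the fixed laminations $\lambda_\pm$. The holonomies of the two resulting families of pleated surfaces agree to first order, up to conjugation. After conjugating one family, they define the same cocycle $\xi(\gamma)=\rho(\gamma)^{-1}\dot\rho(\gamma)$, where $\rho$ is the holonomy of $M$. We call a map $\kappa$ from the universal cover to the infinitesimal isometries \emph{automorphic} if
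\[
\kappa(\gamma x)=\Ad\rho(\gamma)\big(\kappa(x)+\xi(\gamma)\big).
\]

Plaques and lines persist in each family. By Lemma \ref{lem:analytic}, the vectors $p$ and $n$ on $G_\pm$ have continuous variations $\dot p$ and $\dot n$, which are constant along lines. Differentiating the equivariance of $p$ and the integrated form of \eqref{eq:dp} gives
\begin{equation}\label{eq:pdot}
\dot p(\gamma x)=\rho(\gamma)\big(\dot p(x)+\xi(\gamma)p(x)\big),\qquad\qquad d\dot p=\dot n\,d\sigma .
\end{equation}
In particular, $\dot p$ is Lipschitz. Since $p$ and $n$ remain orthonormal, for each point $x$ on a line the set
\[
\cK(x)=\{\kappa\mid \kappa p=\dot p,\ \kappa n=\dot n\}
\]
is an affine line, with direction $z^\flat\wedge l^\flat$. By \eqref{eq:hodge}, the vector $(\ell\kappa)z$ does not depend on $\kappa\in\cK(x)$. It describes the dual deformation of the pleated surface. For general laminations it need not be Lipschitz, so we approximate it.

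\begin{lemma}\label{lem:dual}
For every $\eps>0$ there is an automorphic Lipschitz map $\tilde\kappa$ on $G_\pm$ such that $u=(\ell\tilde\kappa)z$, pulled back to $\Sigma$, has the following property. At almost every point there is an infinitesimal isometry $\kappa$ with
\[
\dot p=\kappa p,\qquad d\dot p=\kappa\,dp,\qquad u=(\ell\kappa)z+O(\eps),\qquad du=(\ell\kappa)\,dz+O(\eps).
\]
The errors are measured on a fixed fundamental domain, with constants independent of $\eps$.
\end{lemma}

\begin{proof}
For a constant infinitesimal isometry $\kappa_0$, put $\delta=\dot p-\kappa_0p$ and
\[
\tilde\kappa_0\,y=\kappa_0\,y-\la y,p\ra\,\delta+\la y,\delta\ra\,p .
\]
Then $\tilde\kappa_0$ is skew and Lipschitz, and $\tilde\kappa_0p=\dot p$. If $x$ lies on a line and $\kappa_0$ is $\eps$-close to $\cK(x)$, then $\delta$ and $d\delta$ are $O(\eps)$ at $x$ by \eqref{eq:pdot}. So are $\tilde\kappa_0-\kappa_0$ and $d\tilde\kappa_0$.

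Cover $\partial_\pm C$ by finitely many flow boxes of the lamination and discs in the plaques, and fix a subordinate partition of unity. Divide the leaves in each box into finitely many bands, separated by plaques. We take the bands so thin that on each of them a single $\kappa_0$ is $\eps$-close to all $\cK(x)$. This is possible by continuity, since closed leaves are isolated and $\cK$ is constant across their annuli. Interpolate between the maps $\tilde\kappa_0$ of adjacent bands inside the separating plaques.

On a disc without a cone point take any $\kappa_0$. On a disc around a cone point take $\kappa_0$ automorphic for the peripheral loop. Such an element exists because the conjugacy class of the holonomy of this loop is fixed. Let $\tilde\kappa$ be obtained by gluing these local maps with the partition of unity. Then $\tilde\kappa p=\dot p$ and
\[
du=(\ell\tilde\kappa)\,dz+(\ell\,d\tilde\kappa)z .
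\]

At a point $x$ on a line, the local maps give values of $(\ell\tilde\kappa_0)z$ that agree up to $O(\eps)$. Hence $(\ell\,d\tilde\kappa)z=O(\eps)$, and we take $\kappa\in\cK(x)$ within $O(\eps)$ of $\tilde\kappa$.

In a plaque, $dp=d\dot p=0$ and so $(d\tilde\kappa)p=0$. By \eqref{eq:hodge}, we have $(\ell\,d\tilde\kappa)z=\omega\,p$ for a 1-form $\omega$. It vanishes on the kernel of $dz$, because $\tilde\kappa$ is a Lipschitz function of $z$ there. For $v\in T$, the element $\kappa_v=z^\flat\wedge v^\flat$ satisfies
\[
\kappa_vp=0,\qquad (\ell\kappa_v)z=0,\qquad (\ell\kappa_v)\,dz=\pm(v\times dz)\,p .
\]
For a suitable $v$, the element $\kappa=\tilde\kappa+\kappa_v$ therefore satisfies all four equations without error.
\end{proof}

\subsection{The integral formula}

By \eqref{eq:pdot}, the variation
\[
w=\la\dot p_+,p_-\ra+\la p_+,\dot p_-\ra
\]
of $\la p_+,p_-\ra$ is a well-defined Lipschitz function on $\Sigma$.

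\begin{proposition}\label{prop:w}
For every flex, $w$ vanishes identically.
\end{proposition}

\begin{proof}
Choose $u_\pm$ as in Lemma \ref{lem:dual}. For this proof, rescale the pairs $(z_\pm,u_\pm)$ by positive functions such that $\la z_\pm,p_\mp\ra=-1$. This multiplies $b_\pm$ by positive functions and preserves the conclusions of Lemmas \ref{lem:positive} and \ref{lem:dual}. Put $r_\pm=-\la z_\mp,dp_\pm\ra$. Define $D=d-r_\pm$ on $p_\pm,\dot p_\pm$ and $D=d+r_\mp$ on $z_\pm,u_\pm$. Then $Dp_\pm=a_\pm$, and $Dz_\pm$ is orthogonal to $p_+$ and $p_-$. Set
\begin{align*}
k&=\la u_+,z_-\ra+\la z_+,u_-\ra,\\
X_\pm&=\la D\dot p_\pm,p_\mp\ra+\la Dp_\pm,\dot p_\mp\ra, &
R&=\la D\dot p_+\wedge Dp_-\ra+\la Dp_+\wedge D\dot p_-\ra,\\
Y_\pm&=\la Du_\pm,z_\mp\ra+\la Dz_\pm,u_\mp\ra, &
Q&=\la Du_+\wedge Dz_-\ra+\la Dz_+\wedge Du_-\ra .
\end{align*}
These expressions descend to $\Sigma$, because $\xi(\gamma)$ and $\ell\xi(\gamma)$ are skew. We consider the 1-form
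\[
\eta=w\,(Y_+-Y_-)-k\,(X_+-X_-).
\]
It is unchanged if $p_\pm,\dot p_\pm$ are multiplied by a positive function and $z_\mp,u_\mp$ are divided by it. To compute $d\eta$ at a given point, we may therefore assume that $r_+=r_-=0$ at that point. There we have
\[
dw=X_++X_-,\qquad dk=Y_++Y_-,\qquad dX_\pm=\mp R-w\,dr_\pm,\qquad dY_\pm=\mp Q+k\,dr_\mp .
\]
In $d\eta$ the terms $X_\pm\wedge Y_\mp$ and $wk\,dr_\pm$ cancel, which leaves
\begin{equation}\label{eq:deta}
\tfrac12\,d\eta=X_+\wedge Y_+-X_-\wedge Y_--w\,Q+k\,R .
\end{equation}

The right hand side is linear in $u_\pm$ and $du_\pm$, with bounded coefficients that do not depend on $\eps$. At the cost of an error $O(\eps)$, we may thus suppose that the equations of Lemma \ref{lem:dual} hold exactly at the given point, with elements $\kappa_\pm$. For $K=\kappa_+-\kappa_-$ we obtain
\begin{align*}
w&=K(p_+,p_-), & X_+&=K(a_+,p_-), & X_-&=K(p_+,a_-), & R&=K(a_+\wedge a_-),\\
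k&=\ell K(z_+,z_-), & Y_+&=\ell K(Dz_+,z_-), & Y_-&=\ell K(z_+,Dz_-), & Q&=\ell K(Dz_+\wedge Dz_-).
\end{align*}
Let $(\pi^+,\pi^-,e^1,e^2)$ be the basis dual to $(p_+,p_-,e_1,e_2)$, and identify the span of $e^1,e^2$ with $F$. Then $z_\pm^\flat=-\pi^\mp$, $(Dz_\pm)^\flat=b_\pm$ and $\vol=\Delta\,\pi^+\wedge\pi^-\wedge e^1\wedge e^2$. Write
\[
K=w\,\pi^+\wedge\pi^-+\alpha\wedge\pi^-+\pi^+\wedge\beta+q\,e^1\wedge e^2,\qquad\alpha,\beta\in F,\quad q\in\R .
\]
This gives $X_+=\la\alpha,a_+\ra$, $X_-=\la\beta,a_-\ra$ and $R=q\,a_+\times a_-$. Formula \eqref{eq:hodge} gives
\[
\Delta k=-q,\qquad \Delta Y_+=-\alpha\times b_+,\qquad \Delta Y_-=\beta\times b_-,\qquad \Delta Q=w\,b_+\times b_- .
\]
Substituting into \eqref{eq:deta}, we find
\begin{equation}\label{eq:main}
-\tfrac\Delta2\,d\eta=\la\alpha,a_+\ra\wedge(\alpha\times b_+)+\la\beta,a_-\ra\wedge(\beta\times b_-)+q^2\,a_+\times a_-+w^2\,b_+\times b_-+O(\eps).
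\end{equation}
The four terms are non-negative by Lemma \ref{lem:positive}. Since $\int_\Sigma d\eta=0$, it follows that
\[
\int_\Sigma\Delta^{-1}w^2\,b_+\times b_-=O(\eps).
\]
The left hand side is independent of $\eps$. Hence $w=0$ on the closure of $\Sigma\setminus Z_-$.

It remains to consider the annuli over the closed leaves of $\lambda_-$. On a segment with constant $z_-$ that crosses such an annulus, $p_+$ and $\dot p_+$ are constant, while $p_-$ and $\dot p_-$ solve $y''=y$ as functions of $\sigma$. So does $w$. As it vanishes at both ends, it vanishes on the segment.
\end{proof}

\subsection{Crossings and ideal tetrahedra}

At a point of $Z_+\cap Z_-$, the endpoints of the two leaves span a tetrahedron with ideal vertices. The geodesics $P_\pm$ contain opposite edges of its dual, which has lightlike faces. Proposition \ref{prop:w} implies that a flex moves each of these tetrahedra rigidly, and we show that it moves all of them in the same way.

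\begin{theorem}\label{thm:rigid}
Every flex of a non-Fuchsian spacetime $M\in\GH$ is zero.
\end{theorem}

\begin{proof}
We work in the universal cover of the complement of the cone points. Let $x\in Z_+\cap Z_-$. By Lemma \ref{lem:cross} and Proposition \ref{prop:w}, the identity $\la\dot p_+,p_-\ra+\la p_+,\dot p_-\ra=0$ holds for any two lines of $Z_+$ and $Z_-$ close to $x$. Every line lies in the support of $d\sigma$. Taking difference quotients in either family or in both, and using \eqref{eq:dp} and \eqref{eq:pdot}, we obtain
\[
\la\dot y_+,y_-\ra+\la y_+,\dot y_-\ra=0\qquad\text{at $x$, for }y_\pm\in\{p_\pm,n_\pm\}.
\]
Thus the Gram matrix of the basis $(p_+,n_+,p_-,n_-)$ is stationary. Equivalently, $\cK_+(x)\cap\cK_-(x)$ consists of a single element $\kappa(x)$.

Now follow a line of $Z_+$. Along it $\cK_+$ is constant. At each of its points there is an element $\kappa\in\cK_+$ with $\kappa p_-=\dot p_-$, since $p_-$ and $\dot p_-$ do not change up to the nearest crossing. This element is unique and Lipschitz along the line, because $p_-\notin P_+$. At crossings it satisfies $\kappa n_-=\dot n_-$, and so
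\[
(d\kappa)\,p_-=d\dot p_--\kappa\,dp_-=0
\]
almost everywhere along the line. A skew endomorphism that annihilates $P_+$ and $p_-$ is zero. Hence $\kappa$ is constant along the line. The same argument applies to the lines of $Z_-$.

We have obtained an automorphic map $\kappa$ on $Z_+\cup Z_-$ that is constant on lines. By Lemma \ref{lem:cross} it is constant near each crossing. As every line reaches a crossing and is followed there by its neighbours, $\kappa$ is locally constant. It therefore extends to a locally constant automorphic map on the complement of a compact subsurface $\Sigma_0\subset\Sigma\setminus(Z_+\cup Z_-)$ that contains the cone points in its interior.

By Proposition \ref{prop:length}, every simple closed curve in $\Sigma_0$ that avoids the cone points bounds a disc with at most one cone point. Hence $\Sigma_0$ lies in a disjoint union of such discs. Their complement is connected and its fundamental group surjects onto $\pi_1S^\circ$. On its preimage, $\kappa$ is then both constant and automorphic, which means that $\xi$ is a coboundary. By (F3) the variations of $h_l$ and $h_r$ vanish, and so $\dot m_\pm=0$.
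\end{proof}

\section{Bending laminations and induced metrics}

\subsection{Bending laminations}

Theorem \ref{thm:rigid} and Proposition \ref{prop:length} combine into a covering argument, which needs no analysis near the Fuchsian locus.

\begin{theorem}\label{thm:bending}
The map $M\mapsto(\lambda_+,\lambda_-)$ is a homeomorphism from the set of non-Fuchsian spacetimes in $\GH$ onto the set of filling pairs of measured laminations.
\end{theorem}

\begin{proof}
Fix $\lambda\neq0$, and let $U\subset\ML$ be the open set of all $\mu$ such that $(\lambda,\mu)$ fills. The spacetimes with $\lambda_+=\lambda$ are parametrized by $h=h_r\in\cT$. By Proposition \ref{prop:length}, the lamination $\lambda_-$ defines a continuous map $\psi:\cT\to U$. By \eqref{eq:mess}, we have $\psi(h)=\mu$ if and only if $E^2_\lambda h=E^{-2}_\mu h$.

Suppose that $\psi(h)=\mu$ and $dE^2_\lambda v=dE^{-2}_\mu v$ for some $v\in T_h\cT$. Then $(dE^1_\lambda v,dE^{-1}_\mu v)$ is a flex, and $v=0$ by Theorem \ref{thm:rigid}. By Lemma \ref{lem:analytic} and the implicit function theorem, the equation $E^2_\lambda h'=E^{-2}_{\mu'}h'$ has a unique solution near $h$ for each $\mu'$ near $\mu$. So $\psi$ is locally injective, and hence a local homeomorphism.

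To see that $\psi$ is proper, let $\mu_j=\psi(h_j)$ converge to $\mu\in U$. By (F2) and Proposition \ref{prop:length}, both $L_{h_j}(\lambda)$ and $L_{h_j}(\mu_j)$ are at most $2A+i(\lambda,\mu_j)$. Write $h_j=E^1_{\nu_j}h_0$. By (F2) again, $i(\nu_j,\lambda)+i(\nu_j,\mu_j)$ is bounded. As $(\lambda,\mu)$ fills, the sequence $\nu_j$ is bounded, and so is $h_j$.

The map $\psi$ is surjective by \cite[Theorem 1.11]{BS2}. It is therefore a finite covering of $U$ by the contractible manifold $\cT$. The fundamental group of an aspherical manifold is torsion free, so this covering has one sheet. The map in the theorem is thus a continuous bijection between manifolds, and hence a homeomorphism.
\end{proof}

The fixed points of $E^2_\mu\circ E^2_\lambda$ are the points of $\psi^{-1}(\mu)$. The proof therefore also answers Question 3.

\begin{corollary}\label{cor:fixed}
If $(\lambda,\mu)$ fills, then $E^1_\mu\circ E^1_\lambda$ has exactly one fixed point in $\cT$. Its differential at this point does not have the eigenvalue $1$.
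\end{corollary}

\subsection{Earthquakes along nearby laminations}

To prescribe the induced metrics, we must vary the laminations, although $\ML$ has no differentiable structure. For non-singular surfaces, this difficulty is treated by Bonahon \cite{Bo} and by Scarinci and Schlenker \cite{SS}. We give a direct argument for cone surfaces, which shows that earthquakes along nearby laminations almost commute. We fix a Riemannian metric on $\cT$.

\begin{lemma}\label{lem:bracket}
Let $\lambda_j$ and $\lambda_j'$ converge to $\lambda$, and put $V_j=e_{\lambda_j'}-e_{\lambda_j}$. For each compact subset of $\cT$ there are $\eps_j\to0$ such that $|[e_{\lambda_j},e_{\lambda'_j}]|\leq\eps_j|V_j|$ at each of its points.
\end{lemma}

\begin{proof}
We work at a point $h$ of the compact set, with constants $c$ independent of $h$ and $j$. Let $\mathrm{dev}$ be its developing map into the hyperboloid in $\R^{2,1}$.

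We first bound the crossings of $\lambda_j$ and $\lambda_j'$. For a lamination $\mu$, let $y_\mu(x)\in\R^{2,1}$ be the $\mu$-integral of the unit normals of the leaves crossed by a path from a base point to $x$, oriented along the path. The map $y_\mu$ is equivariant for an affine action whose cocycle represents $e_\mu$, up to a fixed identification. The function $f_\mu=\la y_\mu,\mathrm{dev}\ra$ is continuous. Along a unit speed geodesic that crosses $\mu$ at angles $\varphi$, it satisfies $f_\mu''-f_\mu=\sin\varphi\,d\mu$.

Choose a smooth map $y$ with the same cocycle as $y_{\lambda'_j}-y_{\lambda_j}$, constant near the cone points, whose first two derivatives are bounded by $c|V_j|$. Then $f=f_{\lambda_j'}-f_{\lambda_j}-\la y,\mathrm{dev}\ra$ descends to $S$. Along geodesics,
\begin{equation}\label{eq:ode}
f''-f=\sin\varphi'\,d\lambda_j'-\sin\varphi\,d\lambda_j+O(|V_j|).
\end{equation}
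Near a cone point $x$ we have $f=f(x)\cosh d(x,\cdot)$, so a positive maximum of $f$ is attained at a regular point. Through this point passes a geodesic segment that does not cross $\lambda_j$, and \eqref{eq:ode} gives $\max f\leq c|V_j|$. Similarly, $\min f\geq-c|V_j|$. Integrating \eqref{eq:ode} against a bump function yields
\begin{equation}\label{eq:crossings}
\int_I\sin\varphi\,d\lambda_j'\leq c\,|V_j|
\end{equation}
for each unit segment $I$ of a leaf of $\lambda_j$. The same holds with the two laminations exchanged.

By (F3), the bracket is up to sign the Hamiltonian vector field of $H=\iint\cos\varphi\,d\lambda_j\,d\lambda_j'$. For two crossing leaves with unit normals $X,X'$ one has
\[
1\mp\cos\varphi=\tfrac12\la X\mp X',X\mp X'\ra .
\]
The variations of these normals with $h$ are continuous in the leaf by Lemma \ref{lem:analytic}. Hence $|d\cos\varphi|\leq\omega(\varphi)\sin\varphi$, where $\omega$ is bounded and tends to $0$ as $\sin\varphi\to0$. Thus
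\[
|dH|\leq\iint\omega(\varphi)\sin\varphi\,d\lambda_j\,d\lambda_j' .
\]
Fix $\delta>0$. By \eqref{eq:crossings}, the crossings with $\sin\varphi<\delta$ contribute at most $c|V_j|\sup_{\sin\varphi<\delta}\omega$.

At any other crossing, one of the two leaves has its tangent direction outside a fixed neighbourhood of the directions tangent to $\lambda$. The unit segments of this leaf through the crossing then avoid a smaller such neighbourhood. Since $\lambda_j,\lambda_j'\to\lambda$, the mass of these segments for the product of transverse measure and arc length tends to $0$. By \eqref{eq:crossings}, these crossings contribute $o(|V_j|)$. Letting $\delta\to0$ proves the claim.
\end{proof}

\begin{proposition}\label{prop:diff}
With the notation of Lemma \ref{lem:bracket}, let $m_j\to m$ and $v_j=V_j(m_j)$. Then for fixed $t$, in a chart around $E^t_\lambda m$,
\[
E^t_{\lambda_j'}m_j-E^t_{\lambda_j}m_j=t\,dE^t_\lambda(v_j)+o(|v_j|).
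\]
\end{proposition}

\begin{proof}
Put $v_j(s)=dE^{-s}_{\lambda'_j}V_j(E^s_{\lambda'_j}m_j)$. Its derivative in $s$ is the image of $[e_{\lambda_j'},V_j]=[e_{\lambda_j},e_{\lambda_j'}]$ under $dE^{-s}_{\lambda'_j}$. By Lemma \ref{lem:bracket} and Gronwall's inequality, $v_j(s)=v_j+o(|v_j|)$ for bounded $s$.

The path $s\mapsto E^{-s}_{\lambda_j}E^s_{\lambda_j'}m_j$ has velocity $dE^{-s}_{\lambda_j}dE^s_{\lambda'_j}v_j(s)$. This equals $v_j+o(|v_j|)$ by Lemma \ref{lem:analytic}. At time $t$ the path is therefore at $m_j+tv_j+o(|v_j|)$, and applying $E^t_{\lambda_j}$ gives the result.
\end{proof}

\subsection{Induced metrics}

Changing $\lambda_+$ with $m_+$ fixed moves $h_l$ and $h_r$ in opposite senses, whereas changing $m_+$ with $\lambda_+$ fixed moves them in the same sense. Proposition \ref{prop:diff} shows that these two variations are related by multiplication by $\ell$. This reduces Question 2 to Theorem \ref{thm:rigid}.

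\begin{theorem}\label{thm:metric}
The map $\GH\to\cT\times\cT$, $M\mapsto(m_+,m_-)$ is a homeomorphism.
\end{theorem}

\begin{proof}
We first show that the map is injective near each non-Fuchsian $M$. Otherwise there are $M_j\neq M_j'$ converging to $M$ with the same metrics $m_{\pm,j}$. Let $\lambda_{\pm,j}$ and $\lambda'_{\pm,j}$ be their bending laminations, and let $v_{\pm,j}$ be the value of $e_{\lambda'_{\pm,j}}-e_{\lambda_{\pm,j}}$ at $m_{\pm,j}$.

These vectors are non-zero, by Proposition \ref{prop:diff} and because $M_j\neq M_j'$. After dividing by $|v_{+,j}|+|v_{-,j}|$ and passing to a subsequence, they converge to a pair $(v_+,v_-)\neq(0,0)$. We compute the changes of $h_l$ and $h_r$ from both sides with \eqref{eq:mess} and Proposition \ref{prop:diff}. This gives
\[
dE^1_{\lambda_+}v_+=-dE^{-1}_{\lambda_-}v_-,\qquad\qquad -dE^{-1}_{\lambda_+}v_+=dE^{1}_{\lambda_-}v_- .
\]
Hence $(v_+,-v_-)$ is a non-zero flex, contrary to Theorem \ref{thm:rigid}.

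Now fix $m\in\cT$. For $\lambda\in\ML$, consider the spacetime with $(m_+,\lambda_+)=(m,\lambda)$, and define $\phi(\lambda)\in\ML$ by $m_-=E^1_{\phi(\lambda)}m$. The map $\phi$ is continuous, $\phi(0)=0$, and $\phi$ is a local homeomorphism away from $0$. It is proper, because $L_{m_-}(\lambda)\leq2A$ by Proposition \ref{prop:length}.

For $\lambda\neq0$, the same proposition gives $L_{m_-}(\lambda)<L_m(\lambda)$. Earthquakes along multiples of $\lambda$ preserve its length. Therefore $\phi(\lambda)$ is neither zero nor a multiple of $\lambda$. It follows that $\phi$ restricts to a finite covering of $\ML\setminus\{0\}$ by itself, and that the induced self-map of a sphere around $0$ has no fixed point. Such a map is homotopic to the antipodal map. Hence the covering is a homotopy equivalence and has one sheet.

So $\phi$ is bijective for every $m$. The map in the theorem is thus a continuous bijection between manifolds, and hence a homeomorphism.
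\end{proof}

\end{document}
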